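\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\numberwithin{lemma}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\image}{im}
\DeclareMathOperator{\arsinh}{arsinh}

\title{The Fried conjecture in dimension three\\ and its failure in higher dimensions}
\author{Claude}
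\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Fried conjecture for every transitive smooth Anosov or pseudo-Anosov flow on a closed $3$-manifold and every acyclic unitary representation. This removes the monodromy conditions of S\'anchez-Morgado and of J\'ez\'equel--Zung. The proof expresses the zeta function through a bordered determinant that counts heteroclinic orbits. We then show by explicit examples that the statement fails for non-transitive flows, for non-unitary representations, and in every dimension $n\geq 4$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Fried conjecture}

Reidemeister torsion is defined from the finitely many cells of a manifold. Fried predicted that it can also be read off from the infinitely many closed orbits of a hyperbolic flow. Let $\varphi$ be a smooth Anosov flow on a closed connected manifold $M$ and let $\rho$ be a finite-dimensional complex representation of $\pi_1(M)$. The twisted Ruelle zeta function is
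\begin{equation}\label{eq:zeta}
\zeta_{\varphi,\rho}(s)=\prod_{\gamma}\det\big(I-\Delta_\gamma e^{-sT_\gamma}\rho(\gamma)\big),\qquad \re s\gg1 .
\end{equation}
Here $\gamma$ runs over the primitive closed orbits, $T_\gamma$ is the period, and $\Delta_\gamma=\pm1$ records whether the unstable bundle is orientable along $\gamma$. This function extends meromorphically to $\C$ \cite{Rugh,Fried95,GLP,DZ}.

\begin{conjecture}[Fried \cite{Fried87,Fried95}]
If $\rho$ is unitary and acyclic, then $\zeta_{\varphi,\rho}$ is holomorphic and non-zero at $0$, and $|\zeta_{\varphi,\rho}(0)|^{\pm1}$ is the Reidemeister torsion $\tau_\rho(M)$. In dimension three the exponent is $-1$.
\end{conjecture}

The conjecture holds for geodesic flows of locally symmetric spaces \cite{Fried86,Shen}. In dimension three, S\'anchez-Morgado \cite{SM93,SM96} proved it for transitive analytic Anosov flows under a \emph{monodromy condition}: for some closed orbit $\gamma$, neither $1$ nor $\Delta_\gamma$ is an eigenvalue of $\rho(\gamma)$. Dang, Guillarmou, Rivi\`ere and Shen \cite{DGRS} treated smooth flows without resonance at zero, such as volume-preserving ones, provided that this condition holds or that $b_1(M)>0$. J\'ez\'equel and Zung \cite{JZ} reached all transitive smooth Anosov and pseudo-Anosov flows, again under a monodromy condition. For orientable $M$, they ask that $1$ not be an eigenvalue of $\rho(g)$ for some $g\in\pi_1(M)$, nor of $\rho(\gamma)$ for any singular orbit $\gamma$. Such conditions exclude, for instance, every representation with values in $SO(2k+1)$.

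Two recent works concern geodesic flows. Humbert and Tao \cite{HT} obtained the torsion formula for generic non-unitary acyclic representations over negatively curved surfaces. Becker and Lawton \cite{BL} disproved the conjecture for certain negatively curved $3$-manifolds, that is, for flows in dimension five.

\subsection{Zeta function for pseudo-Anosov flows}

We use the smooth pseudo-Anosov flows of \cite[\S2]{JZ}. They are smooth and hyperbolic outside finitely many singular orbits, and near those they are glued from smooth half-space models. Smooth Anosov flows on $3$-manifolds are the case without singular orbits. If the weak unstable half-leaves of a primitive orbit $\gamma$ wind $r_1,\dots,r_m$ times around it, the Euler factor of $\gamma$ is
\[
\det\big(I-e^{-sT_\gamma}\rho(\gamma)\big)^{-1}\prod_{i=1}^m\det\big(I-e^{-sr_iT_\gamma}\rho(\gamma)^{r_i}\big).
\]
For a regular orbit this is the factor in \eqref{eq:zeta}. For transitive flows, the product $\zeta_{\varphi,\rho}$ of these factors is meromorphic on $\C$ \cite[Theorem 1]{JZ}.

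We view $\rho$ as a flat bundle $E$, and $\rho(\gamma)$ as parallel transport along $\gamma$. The orientation character of $M$ is denoted by $\varepsilon$. As in \cite{JZ}, torsion is normalized so that a circle with monodromy $A$ has torsion $|\det(I-A)|$.

\subsection{Statement of results}

Our main result is that no monodromy condition is needed.

\begin{theorem}\label{thm:main}
Let $\varphi$ be a transitive smooth pseudo-Anosov flow on a closed $3$-manifold $M$, orientable or not. Let $\rho$ be an acyclic unitary representation of $\pi_1(M)$. Then $\zeta_{\varphi,\rho}$ is holomorphic and non-zero at $0$, and
\[
|\zeta_{\varphi,\rho}(0)|^{-1}=\tau_\rho(M).
\]
\end{theorem}

This follows from Theorem~\ref{thm:general}, which also gives a criterion for non-unitary representations. The second result shows that transitivity, the dimension and unitarity are all essential in Theorem~\ref{thm:main}, even for Anosov flows and representations of rank one.

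\begin{theorem}\label{thm:counter}
There are examples of each of the following kinds on closed orientable manifolds.
\begin{enumerate}[label=(\roman*)]
\item A non-transitive smooth Anosov flow in dimension $3$ and an acyclic unitary character $\rho$, such that $|\zeta_{\varphi,\rho}(0)|$ takes every positive value as $\varphi$ runs over the time changes of this flow.
\item For each $n\geq4$, a family $(\varphi^\delta)$ of transitive volume-preserving analytic Anosov flows on one $n$-manifold and an acyclic unitary character $\rho$, such that $|\zeta_{\varphi^\delta,\rho}(0)|$ is finite, non-zero and not constant in $\delta$.
\item A transitive volume-preserving analytic Anosov flow in dimension $3$ and an acyclic non-unitary character $\rho$, such that $\zeta_{\varphi,\rho}$ has a pole at $0$.
\end{enumerate}
\end{theorem}

Thus the conjecture for transitive Anosov flows is true in dimension three and false in every higher dimension. For $n=5$, its failure was first shown in \cite{BL}.

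\subsection{Strategy of proof}

We start from the formula of \cite{JZ}, which has the shape
\[
\zeta_{\varphi,\rho}(s)=\frac{d_1(s,1)}{d_0(s,1)\,d_2(s,1)\det\Xi_+(s)\det\Xi_-(s)} .
\]
The $d_k(s,z)$ are entire functions attached to a Markov partition, and the matrices $\Xi_\pm$ correct the count of the orbits on its boundary. The monodromy condition makes $\Xi_\pm(0)$ invertible. Without it the formula reads $0/0$ at the origin, and the explicit expression for $d_1(0,z)$ does not determine the limit.

We realize the division by $\det\Xi_+\det\Xi_-$ as a finite-rank perturbation of the transfer operator. The perturbation is made of currents carried by the sides of the rectangles, and its determinant is still entire in $(s,z)$. At $z=1$, cancellations along the sides identify it with $d_0d_2\zeta_{\varphi,\rho}$, up to a factor equal to $1$ at $s=0$. At $s=0$, it is $d_0d_2$ times a finite determinant, which computes the torsion of $M$. Pairing closed orbits with connecting orbits in this way is in the spirit of Hutchings and Lee \cite{HL}. The functional analysis follows Baladi and Tsujii \cite{BT}.

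Parts (ii) and (iii) of Theorem~\ref{thm:counter} come from resonances that cancel at one parameter value but move at different speeds. This mechanism also drives \cite{BL}. We produce it with Blaschke products, whose use in computing resonances is due to Slipantschuk, Bandtlow and Just \cite{SBJ}.

\subsection{Organization of the paper}

Section~\ref{sec:markov} recalls what we need from \cite{JZ} and establishes the relations between sides of rectangles. The perturbed determinants are continued in Section~\ref{sec:det}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:torsion} and Theorem~\ref{thm:counter} in Section~\ref{sec:counter}.

\section{Markov partitions and marked segments}\label{sec:markov}

Until the end of Section~\ref{sec:torsion}, $\varphi$ is a transitive smooth pseudo-Anosov flow on a closed $3$-manifold $M$, and $\rho$ is any finite-dimensional representation.

\subsection{Markov partitions and dynamical determinants}

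Fix disjoint non-empty finite sets $\Gamma^s,\Gamma^u$ of primitive closed orbits whose union contains the singular orbits. By \cite[\S4.3 and \S5.1]{JZ}, there is a Markov partition $(R_\theta)_{\theta\in\Theta}$ with the following properties.
\begin{itemize}
\item The $R_\theta$ are disjoint connected rectangles, each foliated by stable segments and by unstable segments. Each stable side lies in $W^s(\gamma)$ for some $\gamma\in\Gamma^s$, and the orbits in $\Gamma^s$ meet the rectangles only in stable sides. The same holds with $u$ in place of $s$.
\item The first return map is described by a finite directed graph on $\Theta$. An edge $e:\theta\to\vartheta$ comes with a strip $R_e\subset R_\theta$ made of stable segments, a return time $r_e>0$, and a return map $\Phi_e$. This map respects both foliations, and $\Phi_e(R_e)$ is a strip made of unstable segments of $R_\vartheta$. The strips $R_e$ tile the rectangles, and so do the strips $\Phi_e(R_e)$.
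\item Each $R_\theta$ has a chart in $\R^2$ (a half-space chart near singular orbits). In these charts $\Phi_e$ and $r_e$ are restrictions of smooth maps, and the compositions of the $\Phi_e$ are uniformly hyperbolic.
\end{itemize}

Let $E_\theta$ be the space of flat sections of $E$ over $R_\theta$, and let $\rho_e:E_\theta\to E_\vartheta$ be transport along the flow. Orient the unstable direction of each rectangle, and let $\Delta_e=\pm1$ according to whether $\Phi_e$ preserves these orientations. Set
\[
P=\bigoplus_\theta E_\theta,\qquad H=\sum_e\Delta_e\rho_e:P\to P.
\]
A path $w$ in the graph defines $\Phi_w$, $r_w$ and $\rho_w$ by composition. If $w$ is closed, then $\Phi_w$ has a unique fixed point $x_w$. For $k=0,1,2$ and small $z$, put
\begin{equation}\label{eq:dk}
d_k(s,z)=\exp\Bigg(-\sum_{n\geq1}\frac{z^n}{n}\sum_{\substack{w\text{ closed}\\|w|=n}}\frac{e^{-sr_w(x_w)}\tr\rho_w\,\tr\Lambda^kD\Phi_w(x_w)}{|\det(I-D\Phi_w(x_w))|}\Bigg).
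\end{equation}
Choose a point $x_\gamma$ on each $\gamma\in\Gamma^s\cup\Gamma^u$. On $V_+=\bigoplus_{\gamma\in\Gamma^s}E_{x_\gamma}$ and $V_-=\bigoplus_{\gamma'\in\Gamma^u}E_{x_{\gamma'}}$, define
\[
\Xi_+(s)=\bigoplus_{\gamma\in\Gamma^s}\big(I-e^{-sT_\gamma}\rho(\gamma)\big),\qquad
\Xi_-(s)=\bigoplus_{\gamma'\in\Gamma^u}\big(I-\varepsilon_{\gamma'}e^{-sT_{\gamma'}}\rho(\gamma')\big).
\]
We use the following results of \cite{JZ}, none of which involves a monodromy condition.

\begin{proposition}\label{prop:JZ}
The $d_k$ extend to entire functions on $\C^2$ \textup{\cite[\S5.3]{JZ}}. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $d_1(s,1)=d_0(s,1)\,d_2(s,1)\det\Xi_+(s)\det\Xi_-(s)\,\zeta_{\varphi,\rho}(s)$ \textup{\cite[Proposition 5.4.3]{JZ}};
\item $d_1(0,z)=d_0(0,z)\,d_2(0,z)\det(I-zH)$ \textup{\cite[proof of Lemma 5.5.1]{JZ}};
\item if $\rho$ is unitary and $H_0(M;\rho)=H_3(M;\rho)=0$, then $d_0(0,1)\,d_2(0,1)\neq0$ \textup{\cite[Lemmas 5.5.3 and 5.5.6]{JZ}}.
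\end{enumerate}
\end{proposition}

\subsection{Marked segments}

Let $\gamma\in\Gamma^s$. A stable segment is \emph{attached to} $\gamma$ if it is a side contained in $W^s(\gamma)$, or an iterated preimage of such a side under the $\Phi_e$. Every stable side bounds exactly one strip $R_e$, and $\Phi_e$ sends it into a stable side. Hence a segment $b$ attached to $\gamma$ eventually falls into a periodic cycle of sides. On this cycle the return map is a contraction whose fixed point lies on $\gamma$. By the stable manifold theorem, $b$ is a smooth curve in its chart. For $x\in b$, the numbers $t$ such that
\[
\operatorname{dist}\big(\varphi_{t+\tau}(x),\varphi_\tau(x_\gamma)\big)\to0\qquad(\tau\to+\infty)
\]
form a coset of $T_\gamma\Z$. A \emph{marking} of $b$ is a continuous choice $x\mapsto t(x)$. The difference $t(x)-t(y)$ is the sum of the differences of the successive return times of $x$ and $y$. This series converges in $C^\infty$ by contraction, so markings are smooth.

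A marking determines a homotopy class of paths from $b$ to $x_\gamma$: follow the flow for time $t(x)+nT_\gamma$ with $n$ large, join $x_\gamma$ by a short arc, and go $n$ times backward around $\gamma$. We call it the \emph{marking path}.

Let $\mathcal S_\gamma$ be the abelian group generated by the marked co-oriented segments attached to $\gamma$, where reversing the co-orientation changes the sign. Let $X$ act on it by $t\mapsto t+T_\gamma$. Define
\[
L^*b=\sum_e\Phi_e^{-1}(b),
\]
where $e$ runs over the edges entering the rectangle of $b$. Each term carries the pulled-back co-orientation and the marking $t\circ\Phi_e+r_e$.

Reversing time gives the corresponding notions for $\gamma'\in\Gamma^u$. A marking $t'$ of an unstable segment satisfies $\operatorname{dist}(\varphi_{-t'-\tau}(x),\varphi_{-\tau}(x_{\gamma'}))\to0$, and its marking path runs from $x_{\gamma'}$ to the segment. Let $\mathcal U_{\gamma'}$ be the group generated by the marked \emph{oriented} unstable segments attached to $\gamma'$. Let $Y$ act by $t'\mapsto t'+T_{\gamma'}$, and set $La=\sum_e\Phi_e(a\cap R_e)$, with markings increased by $r_e$.

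Let $\mathcal O_{\gamma\gamma'}$ be the free abelian group on the triples $(x,t,t')$, where $t$ and $t'$ mark $x\in W^s(\gamma)\cap W^u(\gamma')$ as above, modulo
\[
(x,t,t')\sim(\varphi_\tau(x),t-\tau,t'+\tau).
\]
Since $\gamma\neq\gamma'$, the orbit of $x$ is not periodic. Therefore $\mathcal O_{\gamma\gamma'}$ is a \emph{free} module over $\Z[X^{\pm1},Y^{\pm1}]$. Define a pairing $\mathcal S_\gamma\times\mathcal U_{\gamma'}\to\mathcal O_{\gamma\gamma'}$ as follows. If $b$ and $a$ lie in different rectangles, then $\langle b,a\rangle=0$. Otherwise they meet in one point $x$, and $\langle b,a\rangle=\pm(x,t(x),t'(x))$, with the sign of the intersection. The pairing commutes with $X$ and $Y$, and
\begin{equation}\label{eq:adjoint}
\langle L^*b,a\rangle=\langle b,La\rangle .
\end{equation}

We now bring in $\rho$. Let $\ev_s(x,t,t'):E_{x_{\gamma'}}\to E_{x_\gamma}$ be $e^{-s(t+t')}$ times transport along the two marking paths. Under $\ev_s$, the operator $X$ becomes left multiplication by $e^{-sT_\gamma}\rho(\gamma)$, and $Y$ becomes right multiplication by $e^{-sT_{\gamma'}}\rho(\gamma')$. We write $[b,a]_s=\ev_s\langle b,a\rangle$.

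For $b\subset R_\theta$, let $\bar b:P\to E_\theta\to E_{x_\gamma}$ be transport along the marking path. We give it the sign $\pm$ according to whether the co-orientation of $b$ is the chosen orientation of the unstable direction. Define $\bar a:E_{x_{\gamma'}}\to P$ in the same way. Then
\begin{equation}\label{eq:bars}
[b,a]_0=\bar b\,\bar a,\qquad \overline{L^*b}=\bar bH,\qquad \overline{La}=H\bar a .
\end{equation}

Finally we allow matrix coefficients. A \emph{stable chain} with values in a finite-dimensional space $W$ is a finite formal sum $\fb=\sum\lambda_ib_i$, with $b_i\in\mathcal S_{\gamma_i}$ and linear maps $\lambda_i:E_{x_{\gamma_i}}\to W$. An \emph{unstable chain} on $W$ is a sum $\fa=\sum a_j\lambda'_j$, with $a_j\in\mathcal U_{\gamma'_j}$ and $\lambda'_j:W\to E_{x_{\gamma_j'}}$. The notations $[\fb,\fa]_s$, $\bar\fb$ and $\bar\fa$ extend by linearity. Every rectangle has sides, so every linear map $P\to W$ is some $\bar\fb$, and every linear map $W\to P$ is some $\bar\fa$.

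\subsection{Relations between the sides}

Choose one marking on every side of every rectangle. Let $\bb_\gamma\in\mathcal S_\gamma$ be the sum of the stable sides in $W^s(\gamma)$, each co-oriented toward the interior of its rectangle.

Fix an orientation of $M$ at $x_{\gamma'}$ and transport it along the marking path of an unstable side. Together with the flow direction, it orients the rectangle, and hence the side as part of the boundary. We call this the \emph{natural orientation} of the marked side. Let $\ba_{\gamma'}\in\mathcal U_{\gamma'}$ be the sum of the naturally oriented unstable sides in $W^u(\gamma')$.

\begin{lemma}\label{lem:relations}
There are $\bb'_\gamma\in\mathcal S_\gamma$, $\ba'_{\gamma'}\in\mathcal U_{\gamma'}$ and $\bc_{\gamma\gamma'}\in\mathcal O_{\gamma\gamma'}$ such that
\begin{align}
(I-L^*)\bb_\gamma+(1-X)\bb'_\gamma&=0,& (I-L)\ba_{\gamma'}+(1-\varepsilon_{\gamma'}Y)\ba'_{\gamma'}&=0,\label{eq:rel1}\\
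\langle\bb_\gamma,\ba'_{\gamma'}\rangle+(1-X)\bc_{\gamma\gamma'}&=0,& \langle\bb'_\gamma,\ba_{\gamma'}\rangle+(1-\varepsilon_{\gamma'}Y)\bc_{\gamma\gamma'}&=0.\label{eq:rel2}
\end{align}
\end{lemma}

\begin{proof}
Working modulo $1-X$ amounts to forgetting the markings. Now $L^*\bb_\gamma$ is the sum of those stable sides of the strips $R_e$ that lie in $W^s(\gamma)$, each co-oriented toward its strip. A side of a rectangle occurs once in this sum. A segment shared by two strips occurs twice, with opposite co-orientations. Hence $L^*\bb_\gamma\equiv\bb_\gamma$ modulo $1-X$, which gives $\bb'_\gamma$.

Similarly, $L\ba_{\gamma'}$ is the sum of the unstable sides of the strips $\Phi_e(R_e)$ that lie in $W^u(\gamma')$, each naturally oriented with respect to its strip. The operator $\varepsilon_{\gamma'}Y$ shifts the marking and preserves the property of being naturally oriented. So modulo $1-\varepsilon_{\gamma'}Y$ we may change markings freely. With equal markings, the two occurrences of a shared segment have opposite orientations. This gives $\ba'_{\gamma'}$.

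By \eqref{eq:adjoint} and \eqref{eq:rel1},
\[
(1-X)\langle\bb'_\gamma,\ba_{\gamma'}\rangle=-\langle\bb_\gamma,(I-L)\ba_{\gamma'}\rangle=(1-\varepsilon_{\gamma'}Y)\langle\bb_\gamma,\ba'_{\gamma'}\rangle .
\]
The elements $1-X$ and $1-\varepsilon_{\gamma'}Y$ are coprime in the factorial ring $\Z[X^{\pm1},Y^{\pm1}]$, and $\mathcal O_{\gamma\gamma'}$ is a free module. This gives $\bc_{\gamma\gamma'}$.
\end{proof}

We assemble these elements into stable chains $\bb,\bb'$ with values in $V_+$, unstable chains $\ba,\ba'$ on $V_-$, and an entire function $c(s)=(\ev_s\bc_{\gamma\gamma'}):V_-\to V_+$.

\section{Dynamical determinants and Green functions}\label{sec:det}

In this section we show that the dynamical determinant remains entire after a finite-rank perturbation by currents carried by marked segments.

\subsection{Green functions}

For a stable chain $\fb$ and an unstable chain $\fa$, define
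\[
G_{\fb,\fa}(s,z)=\sum_{n\geq0}z^n[\fb,L^n\fa]_s .
\]
The series converges for small $z$, locally uniformly in $s$. It also converges for $|z|\leq1$ when $\re s\gg1$. By \eqref{eq:bars},
\begin{equation}\label{eq:G0}
G_{\fb,\fa}(0,z)=\bar\fb\,(I-zH)^{-1}\bar\fa .
\end{equation}
At $z=1$ the series telescopes on $(I-L)\ba$ and on $(I-L^*)\bb$. So \eqref{eq:rel1} gives, for $\re s\gg1$ and all $\fb,\fa$,
\begin{equation}\label{eq:G1}
G_{\fb,\ba'}(s,1)\,\Xi_-(s)=-[\fb,\ba]_s,\qquad \Xi_+(s)\,G_{\bb',\fa}(s,1)=-[\bb,\fa]_s .
\end{equation}

\begin{proposition}\label{prop:entire}
Suppose that the Markov partition is sufficiently subdivided. Let $\fb$ be a stable chain with values in $W$, let $\fa$ be an unstable chain on $W$, and let $K:\C\to\operatorname{End}(W)$ be entire. Then
\[
d_1(s,z)\det\big(K(s)-G_{\fb,\fa}(s,z)\big)
\]
extends to an entire function on $\C^2$.
\end{proposition}

The required subdivision depends only on the flow, and we assume from now on that it was made at the outset.

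\subsection{Proof of Proposition~\ref{prop:entire}}

We use the method of \cite{BT}, in which the transfer operator is split into a small triangular part and a smoothing part. We give the argument in full because we need the currents to belong to the spaces involved.

\emph{Step 1: coordinates.} Uniform hyperbolicity provides norms on the stable and unstable lines, continuous in the symbolic itinerary, for which every single return contracts or expands by a definite factor. Subdivide the rectangles according to long itineraries, as in \cite[\S5.1]{JZ}. On each piece, take affine coordinates whose axes are the unstable and stable lines at one point, normalized by these norms.

We then have small discs $O_\theta\supset R_\theta$ with the following properties. For each edge $e$ leaving $\theta$, the maps $\Phi_e$ and $r_e$ are smooth on $O_\theta$, and $D\Phi_e$ is as close as we wish to a constant matrix $\operatorname{diag}(\lambda_e,\mu_e)$. The numbers $|\lambda_e|$ and $|\mu_e|^{-1}$ stay in a fixed compact subset of $(1,\infty)$. Unstable segments are nearly horizontal and stable segments are nearly vertical. With $Q(v)=v_1^2-v_2^2$, there is $c_0>0$ such that
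\begin{equation}\label{eq:Q}
Q(Av)-Q(v)\geq c_0|v|^2
\end{equation}
whenever $A$ or its transpose is an average of values of $D\Phi_e$ on $O_\theta$.

If two orbits follow the same path while staying in the discs, then by \eqref{eq:Q} the value of $Q$ on their difference increases strictly, unless they coincide. So each closed path carries only one periodic orbit in the discs. Likewise, each path carries only one orbit from a given nearly horizontal arc to a given nearly vertical arc. For the segments of our chains, slightly extended, these orbits are the ones in the rectangles.

We may assume that all the $O_\theta$ and $\Phi_e(O_\theta)$ lie in $(-1,1)^2\subset\R^2/2\pi\Z^2$. Choose $\chi_\theta\in C_c^\infty(O_\theta)$ equal to $1$ near $R_\theta$. For families $\omega=(\omega_\theta)$ of $E_\theta^*$-valued $1$-forms on this torus, set
\[
(\cL\omega)_\theta=\sum_{e:\theta\to\vartheta}\chi_\theta\,e^{-sr_e}\,{}^t\!\rho_e\,\Phi_e^*\omega_\vartheta .
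\]
This operator is bounded on $L^2$. Everything below is holomorphic in $s$, with estimates that are locally uniform in $s$.

\emph{Step 2: the splitting.} The Fourier matrix $\cL(\xi,\eta)$, for $\xi,\eta\in\Z^2$, consists of integrals with phases $\eta\cdot\Phi_e(x)-\xi\cdot x$. Fix a small $c_1>0$. By integration by parts, $\cL(\xi,\eta)=O((|\xi|+|\eta|)^{-\infty})$ unless
\[
|\xi-{}^t\!D\Phi_e(x)\eta|\leq c_1(|\xi|+|\eta|)
\]
for some $e$ and $x$. In that case \eqref{eq:Q} gives $Q(\xi)-Q(\eta)\geq c_2(|\xi|^2+|\eta|^2)$. Hence $\arsinh Q(\xi)-\arsinh Q(\eta)\geq\kappa$ for a constant $\kappa>0$, provided $(\xi,\eta)\neq0$. Put $\nu(\xi)=\lfloor\kappa^{-1}\arsinh Q(\xi)\rfloor$. We conclude that the entries with $\nu(\xi)\leq\nu(\eta)$ decay rapidly.

Let $\cL_c$ be the matrix formed by these entries, and let $\cL_b=\cL-\cL_c$. For $N>0$, let $\cH_N$ be the Hilbert space with norm
\[
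\|\omega\|_N^2=\sum_\xi e^{-2N\nu(\xi)}|\hat\omega(\xi)|^2 .
\]
The weight and its inverse grow at most polynomially, so $\cL_c$ is of trace class on $\cH_N$. If $\Pi_n$ denotes the projection on the frequencies with $\nu=n$, then $\cL_b=\sum_{j\geq1}\sum_n\Pi_{n+j}\cL\Pi_n$. By orthogonality, the inner sum has norm at most $e^{-Nj}\|\cL\|_{L^2}$ on $\cH_N$. Thus
\[
\|\cL_b\|_N\leq\|\cL\|_{L^2}/(e^N-1).
\]
Given $R>0$, we may therefore choose $N$ so that $I-z\cL_b$ is invertible for $|s|,|z|<R$.

\emph{Step 3: the determinant.} The operator $\cL^n-\cL_b^n$ is of trace class. The diagonal of $\cL_b^n$ vanishes, since $\cL_b$ strictly increases $\nu$. Hence
\[
\tr(\cL^n-\cL_b^n)=\sum_\xi\tr\cL^n(\xi,\xi),
\]
with absolute convergence. Multiply the terms by the Fourier coefficients of an approximate identity and pass to the limit. By Step 1, the result is the inner sum in \eqref{eq:dk} for $k=1$. Consequently the Fredholm determinant of
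\[
\mathcal B=(I-z\cL_b)^{-1}(I-z\cL)=I-z(I-z\cL_b)^{-1}\cL_c
\]
equals $d_1(s,z)$ for small $z$.

\emph{Step 4: the currents.} Extend a marked stable segment $b$ and its marking slightly, and multiply $e^{-st}$ by a cutoff equal to $1$ on $b$. Let $\delta_b$ be the distributional $1$-form whose integral along a transverse curve is the signed intersection number with the extended segment. The Fourier coefficients of $e^{-st}\delta_b$ are bounded. They decay rapidly on $\{Q(\xi)\leq|\xi|^2/2\}$, because $b$ is nearly vertical. On the complement, $e^{-N\nu(\xi)}=O(|\xi|^{-2N/\kappa})$. So $e^{-st}\delta_b\in\cH_N$ for large $N$. By the symmetric argument, $\omega\mapsto\int_ae^{-st'}\omega$ is continuous on $\cH_N$ for each marked unstable segment $a$.

Including transport along the marking paths and the matrix coefficients, we obtain bounded maps $J_\fb:W^*\to\cH_N$ and $J_\fa:\cH_N\to W^*$. Mollifications of $e^{-st}\delta_b$ converge in $\cH_N$, and on them $\cL^n$ acts by pullback. All the intersections involved are transverse. Passing to the limit and using Step 1, we get
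\[
J_\fa\cL^nJ_\fb={}^t[\fb,L^n\fa]_s .
\]

\emph{Step 5: conclusion.} On $\cH_N\oplus W^*$, the operator
\[
\begin{pmatrix}\mathcal B&(I-z\cL_b)^{-1}J_\fb\\ J_\fa&{}^t\!K(s)\end{pmatrix}
\]
differs from the identity by a trace class operator, and it is holomorphic for $|s|,|z|<R$. For small $z$, the Schur complement formula shows that its determinant is
\[
\det\mathcal B\cdot\det\big({}^t\!K-J_\fa(I-z\cL)^{-1}J_\fb\big)=d_1\det(K-G_{\fb,\fa}).
\]
Since $R$ is arbitrary, the proposition follows.\qed

\section{Zeta functions and Reidemeister torsion}\label{sec:torsion}

We first show that the relations of Lemma~\ref{lem:relations}, at $s=0$, describe the twisted chain complex of $M$. We then prove Theorem~\ref{thm:main}.

\subsection{The twisted chain complex}

Consider the sequence
\begin{equation}\label{eq:complex}
0\to V_-\xrightarrow{\ \partial_3\ }V_-\oplus P\xrightarrow{\ \partial_2\ }P\oplus V_+\xrightarrow{\ \partial_1\ }V_+\to0,
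\end{equation}
where
\[
\partial_3=\begin{pmatrix}\Xi_-(0)\\ \bar\ba\end{pmatrix},\qquad
\partial_2=\begin{pmatrix}\bar\ba'&I-H\\ c(0)&\bar\bb'\end{pmatrix},\qquad
\partial_1=\begin{pmatrix}\bar\bb&\Xi_+(0)\end{pmatrix}.
\]
By \eqref{eq:bars}, the four relations of Lemma~\ref{lem:relations} imply $\partial_2\partial_3=0$ and $\partial_1\partial_2=0$.

\begin{proposition}\label{prop:complex}
The complex \eqref{eq:complex} is simple homotopy equivalent to the twisted cellular chain complex of $M$. In particular, it computes $H_*(M;\rho)$ and $\tau_\rho(M)$.
\end{proposition}

\begin{proof}
\emph{The cells.} We use the decomposition of $M$ from the proof of \cite[Proposition 6.3.1]{JZ}. It goes back to S\'anchez-Morgado and does not involve $\rho$.

Let $U_\theta$ be the flow box swept out by $R_\theta$ until its first return. It is the product of a stable interval with a disc $\Sigma_\theta$. The boundary of $\Sigma_\theta$ consists of an unstable arc $I_\theta$ across $R_\theta$, one copy of $I_\vartheta$ for each edge $\theta\to\vartheta$, and flow segments. The sides of $R_\theta$ sweep out the stable and unstable faces of $U_\theta$. By the Markov property, the union of the stable faces is forward invariant and retracts onto $\bigcup\Gamma^s$. Likewise, the union of the unstable faces is backward invariant and retracts onto $\bigcup\Gamma^u$.

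Let $M'$ be $M$ cut open along the unstable faces. Its boundary is tiled by these faces, two for each $\theta$. We recover $M$ by gluing in, for each $\gamma'\in\Gamma^u$, a disc bundle $N_{\gamma'}$ over the circle with core $\gamma'$.

Let $Z\subset M'$ be the union of the stable faces. We obtain $M'$ from $Z$ by attaching each $R_\theta$ along its stable sides, and then each $U_\theta$ along the product of the stable interval with $\partial\Sigma_\theta$. These pieces collapse onto a $1$-cell $I_\theta$ and a $2$-cell $\Sigma_\theta$. The forward flow retracts $Z$ onto $\bigcup\Gamma^s$. Since the Whitehead group of $\Z$ vanishes, we may replace $Z$ by one vertex $x_\gamma$ and one loop for each $\gamma\in\Gamma^s$. Finally, each $N_{\gamma'}$ adds a meridian disc and a $3$-cell. The resulting chain groups are those of \eqref{eq:complex}.

\emph{Five blocks of the boundary maps.} We compute each block up to an overall sign.

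The loops have boundary $\Xi_+(0)$. The $P$-component of $\partial\Sigma_\theta$ is given by $I-H$. The endpoints of $I_\theta$ lie on the two stable sides of $R_\theta$, and we may join them to the vertices by the chosen marking paths, which run in $Z$. One endpoint is initial and the other is final, in agreement with the two inward co-orientations. So the $I_\theta$ have boundary $\bar\bb$.

For the $3$-cells, work in the infinite cyclic cover of $N_{\gamma'}$, with deck transformation $Y$. The lifts of an unstable face correspond to the markings of the side that sweeps it out. Let $B$ be a lift of the $3$-cell, lying between a meridian disc $m$ and $Ym$. Then $\partial B$ is $(1-\varepsilon_{\gamma'}Y)m$ plus a chain of faces. The locally finite sum $\sum_n(\varepsilon_{\gamma'}Y)^nB$ is the fundamental class of the cover. Hence, modulo $1-\varepsilon_{\gamma'}Y$, this chain contains exactly one lift of each face, with its boundary orientation. Adding a chain of faces to $m$ is an elementary change of basis. After such a change, the lifts that occur are exactly those given by our chosen markings. An unstable face of $U_\theta$ collapses onto $\Sigma_\theta$. Up to a universal sign, its boundary orientation is the product of the natural orientation of its side with the flow direction. So the two blocks of the boundary of the $3$-cells are $\Xi_-(0)$ and $\bar\ba$.

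These five blocks link the six summands of \eqref{eq:complex} in a tree. We can therefore make all five signs positive by reorienting cells.

\emph{The remaining blocks.} So far everything makes sense for the local system with fibre $\Z[\pi_1(M)]$, for which all our maps are matrices over the group ring. Closed orbits of a pseudo-Anosov flow have infinite order in $\pi_1(M)$; see \cite{GO,FM}, passing to the orientation cover if necessary. If $g$ has infinite order, then $1\pm g$ is neither a left nor a right zero divisor in the group ring. Thus $\Xi_\pm(0)$ can be cancelled on either side.

It follows that the equations $\partial_2\partial_3=0$ and $\partial_1\partial_2=0$ determine the three remaining blocks of $\partial_2$ from the five that we know. Since $\bar\ba'$, $\bar\bb'$ and $c(0)$ solve these equations over the group ring, they are those blocks. Tensoring with $\rho$ finishes the proof.
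\end{proof}

\subsection{Fried's conjecture}

Assume that $H_0(M;\rho)=H_3(M;\rho)=0$. Then $\partial_3$ has a left inverse $j$ and $\partial_1$ has a right inverse $k$. We write them as
\[
j=\begin{pmatrix}\alpha_0&\bar\alpha\end{pmatrix},\qquad k=\begin{pmatrix}\bar\beta\\ \beta_0\end{pmatrix},
\]
where $\alpha$ is a stable chain with values in $V_-$ and $\beta$ is an unstable chain on $V_+$. Define an endomorphism of $V_-\oplus P\oplus V_+$ by
\[
\mathsf D(z)=\begin{pmatrix}\alpha_0&\bar\alpha&0\\ \bar\ba'&I-zH&\bar\beta\\ c(0)&\bar\bb'&\beta_0\end{pmatrix}.
\]
If $C_*$ denotes the complex \eqref{eq:complex}, then $\mathsf D(1)$ is the map
\[
C_2\oplus C_0\to C_3\oplus C_1,\qquad(x,y)\mapsto(jx,\ \partial_2x+ky).
\]
Decompose $C_2=\image\partial_3\oplus\ker j$ and $C_1=\ker\partial_1\oplus\image k$. In these decompositions, $\mathsf D(1)$ is the direct sum of the inverse of $\partial_3$, the map $\partial_2:\ker j\to\ker\partial_1$, and the inverse of $\partial_1$. Hence $\det\mathsf D(1)\neq0$ exactly when $\rho$ is acyclic, and then $\det\mathsf D(1)$ is, up to sign, the inverse of the torsion of $C_*$. For unitary acyclic $\rho$, Proposition~\ref{prop:complex} gives
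\begin{equation}\label{eq:torsion}
|\det\mathsf D(1)|^{-1}=\tau_\rho(M).
\end{equation}

\begin{theorem}\label{thm:general}
Let $\rho$ be a finite-dimensional complex representation such that $H_0(M;\rho)=H_3(M;\rho)=0$ and $d_0(0,1)\,d_2(0,1)\neq0$. Then $\zeta_{\varphi,\rho}$ is holomorphic at $0$, and
\[
\zeta_{\varphi,\rho}(0)=\det\mathsf D(1).
\]
In particular, $\zeta_{\varphi,\rho}(0)\neq0$ if and only if $\rho$ is acyclic.
\end{theorem}

\begin{proof}
On $V_-\oplus V_+$, consider
\[
\mathsf M(s,z)=\begin{pmatrix}\alpha_0&0\\ c(s)&\beta_0\end{pmatrix}-\begin{pmatrix}G_{\alpha,\ba'}&G_{\alpha,\beta}\\ G_{\bb',\ba'}&G_{\bb',\beta}\end{pmatrix}(s,z).
\]
By Proposition~\ref{prop:entire}, the function $F=d_1\det\mathsf M$ is entire on $\C^2$. We compute $F(0,1)$ along the two lines $s=0$ and $z=1$.

For $s=0$ and small $z$, equation \eqref{eq:G0} shows that $\mathsf M(0,z)$ is the Schur complement of the middle block of $\mathsf D(z)$. With Proposition~\ref{prop:JZ}(ii), we get
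\begin{equation}\label{eq:line1}
F(0,z)=d_0(0,z)\,d_2(0,z)\det\mathsf D(z).
\end{equation}
Both sides are entire, so this holds for all $z$.

For $z=1$ and $\re s\gg1$, we use \eqref{eq:G1}. The lower left block of $\mathsf M(s,1)$ is
\[
\big(c(s)\,\Xi_-(s)+[\bb',\ba]_s\big)\,\Xi_-(s)^{-1},
\]
which vanishes by \eqref{eq:rel2}. The diagonal blocks are
\[
\big(\alpha_0\Xi_-(s)+[\alpha,\ba]_s\big)\,\Xi_-(s)^{-1}\qquad\text{and}\qquad\Xi_+(s)^{-1}\big(\Xi_+(s)\beta_0+[\bb,\beta]_s\big).
\]
The two expressions in parentheses are entire in $s$. At $s=0$ they equal $j\partial_3=I$ and $\partial_1k=I$. So the product $h(s)$ of their determinants is entire, and $h(0)=1$. Proposition~\ref{prop:JZ}(i) now gives
\begin{equation}\label{eq:line2}
F(s,1)=h(s)\,d_0(s,1)\,d_2(s,1)\,\zeta_{\varphi,\rho}(s),
\end{equation}
first for $\re s\gg1$, and then on $\C$ by continuation. The factor in front of $\zeta_{\varphi,\rho}$ is non-zero at $s=0$, so $\zeta_{\varphi,\rho}$ is holomorphic there. Comparing \eqref{eq:line2} at $s=0$ with \eqref{eq:line1} at $z=1$ gives its value.
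\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:JZ}(iii), Theorem~\ref{thm:general} applies to every acyclic unitary representation. The result then follows from \eqref{eq:torsion}.
\end{proof}

\section{Counterexamples}\label{sec:counter}

This section proves Theorem~\ref{thm:counter}, and its notation is independent of the previous ones.

\subsection{A non-transitive flow}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(i)]
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^2$, so that $\det(I-A)=-5$. Let $N$ be the mapping torus of $A$ on $\T^2$, let $\gamma_0$ be the orbit of the origin, and let $W$ be the complement of an open tubular neighbourhood of $\gamma_0$.

The construction of Franks and Williams \cite{FW}, see also \cite{BBY}, gives a smooth Anosov flow on the double $M=W_1\cup_{\partial W}W_2$ of $W$. It is the suspension of a derived-from-Anosov attractor on $W_1$, and the time reversal of that suspension on $W_2$. Up to this reversal, the closed orbits in $W_i$ have the same periods and the same homotopy classes in $N$ as those of the suspension of $A$, except that $\gamma_0$ occurs twice. All the signs $\Delta_\gamma$ equal $1$.

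The group $\Z^2/(I-A)\Z^2$ has order $5$. So $\pi_1(N)=\Z^2\rtimes\Z$ has a unitary character $\chi$ that is trivial on $\gamma_0$ and non-trivial on $\Z^2$. It is trivial on $\partial W$. Let $\rho$ be the character of $\pi_1(M)$ that is trivial on $W_1$ and equals $\chi$ on $W_2$.

We check that $\rho$ is acyclic. We have $H_*(\T^2;\chi)=0$, hence $H_*(N;\chi)=0$. By excision, $H_*(W_2;\chi)$ therefore has as a basis the meridian of $\gamma_0$ in degree $1$ and the class $[\partial W]$ in degree $2$. On the other hand, $W$ has the rational homology of a circle. So $H_*(M,W_2;\rho)=H_*(W_1,\partial W;\C)$ has as a basis the punctured fibre and the class $[W_1]$. The connecting map sends the second basis to the first, up to signs. Thus $H_*(M;\rho)=0$.

By the Lefschetz formula, the Euler product of the suspension of $A$, in the variable $z=e^{-s}$, is $\det(I-zA)/(1-z)^2$. Twisted by $\chi$ or by $\bar\chi$, it is $1$. The extra copy of $\gamma_0$ multiplies each of these by $1-z$. Now make a time change that multiplies the periods by $\ell_1>0$ on the attractor and by $\ell_2>0$ on the repeller. The flow remains Anosov, and
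\[
\zeta_{\varphi,\rho}(s)=\det(I-e^{-\ell_1s}A)\,\frac{1-e^{-\ell_2s}}{1-e^{-\ell_1s}},\qquad\zeta_{\varphi,\rho}(0)=-5\,\frac{\ell_2}{\ell_1}.\qedhere
\]
\end{proof}

\subsection{Anosov diffeomorphisms with explicit resonances}

Write $\T=\R/\Z$ and $\mathrm e(x)=e^{2\pi ix}$. Let $d\geq2$, let $J$ be the \emph{set} $\{-1,1,d-1\}$, and let $p=|J|$. Thus $p=2$ if $d=2$, and $p=3$ otherwise. For $a\in\C$ with $0<|a|<1$, define $\psi:\T\to\T$ by
\[
\mathrm e(\psi(x))=\mathrm e(x)^p\,b(\mathrm e(x)),\qquad b(w)=\frac{w+a}{1+\bar aw}.
\]
Then $\psi$ has degree $p+1$ and $\psi'>p$. A solution $(x_j)\in\T^\Z$ of the recurrence
\[
\sum_{i\in J}x_{j+i}=\psi(x_j)
\]
is determined by $x=(x_{-1},\dots,x_{d-2})$, and the shift defines an analytic diffeomorphism $f$ of $\T^d$. We have $Df(x)=C(\psi'(x_0))$, where $C(y)$ is the companion matrix of the polynomial $\sum_{i\in J}\mu^{i+1}-y\mu$. Hence $f$ preserves volume and is homotopic to the linear map $C(p+1)$.

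By Mather's criterion \cite{Mather}, $f$ is Anosov if $I-f_*$ is invertible on continuous vector fields. Eliminating all the components but one reduces this to the invertibility on $C^0(\T^d)$ of
\[
h\mapsto\psi'(x_0)\,h-\sum_{i\in J}h\circ f^i ,
\]
which holds because $\min\psi'>p$. So $f$ is Anosov, and it is transitive since it preserves volume.

Note that $1$ is an eigenvalue of $C(p)$. Define
\[
\kappa_n=\frac1n\,\frac{d}{dy}\Big|_{y=p}\det\big(I-C(y)^n\big).
\]

\begin{lemma}\label{lem:traces}
For $n>d$ and $0\leq k\leq d$,
\begin{equation}\label{eq:trace}
\sum_{f^nx=x}\frac{\tr\Lambda^kDf^n(x)}{|\det(I-Df^n(x))|}=\tr\Lambda^kC(p+1)^n+\sum_{m\geq1}(a^{mn}+\bar a^{mn})\tr\Lambda^kC(p)^n .
\end{equation}
Moreover, there are matrices $K_k$, independent of $n$, such that
\begin{equation}\label{eq:weighted}
\begin{split}
\sum_{f^nx=x}\mathrm e(-x_0)\operatorname{sign}\det(I-Df^n(x))={}&\sum_k\tr\big(K_k\Lambda^kC(p+1)^{n-1}\big)\\
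&+(1-|a|^2)\,\kappa_n\sum_{m\geq1}a^{mn-1}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The fixed points of $f^n$ are the zeros of the map $F:\T^{\Z/n}\to\T^{\Z/n}$ given by $F_j=\psi(x_j)-\sum_{i\in J}x_{j+i}$. Eliminating the variables one at a time gives $|\det DF|=|\det(I-Df^n)|$. Let $q\in\{0,1\}$. By Poisson summation with a Gaussian regularization,
\[
\sum_{f^nx=x}\frac{\mathrm e(-qx_0)\tr\Lambda^kDf^n}{|\det(I-Df^n)|}=\sum_{(m_j)\in\Z^n}\tr\big(A_{n-1}\cdots A_0\big),
\]
where
\[
A_j=\int_\T\mathrm e\big(m_j\psi(x)-\ell_jx\big)\,\Lambda^kC(\psi'(x))\,dx,\qquad \ell_j=q\,\delta_{j0}+\sum_{i\in J}m_{j-i}.
\]
The matrix $C(y)-C(0)$ has rank at most one, so $\Lambda^kC(y)$ is affine in $y$. If $m_j\neq0$, an integration by parts then shows that $A_j$ is $\Lambda^kC(\ell_j/m_j)$ times the Fourier coefficient of $w^{\ell_j-pm_j}$ in $b(w)^{m_j}$. As $b$ is holomorphic in the disc and unimodular on the circle, this coefficient vanishes unless $\ell_j/m_j\geq p$.

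We claim that only constant sequences $(m_j)$ contribute. Take a non-zero contributing sequence and consider the indices where $|m_j|$ is maximal. At such an index $j\neq0$, the inequality $\ell_j/m_j\geq p$ forces $m_{j-1}=m_{j+1}=m_j$. At $j=0$, since $q\leq1$, it forces at least one of $m_{\pm1}$ to equal $m_0$. So the maximum is attained at some $j\neq0$, and from there it spreads around the whole cycle. This proves the claim.

Let $m_j=m$ for all $j$. If $q=0$, then $A_j$ equals $\Lambda^kC(p+1)$, $a^m\Lambda^kC(p)$ or $\bar a^{|m|}\Lambda^kC(p)$, according as $m=0$, $m>0$ or $m<0$. This gives \eqref{eq:trace}.

If $q=1$, only $A_0$ changes, and we take the alternating sum over $k$. The term $m=0$ gives the first sum in \eqref{eq:weighted}, and the terms $m<0$ vanish. For $m>0$ we have $A_0=m(1-|a|^2)a^{m-1}\Lambda^kC(p+1/m)$, so the contribution is
\[
m(1-|a|^2)\,a^{mn-1}\det\big(I-C(p)^{n-1}C(p+1/m)\big).
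\]
The function $y\mapsto\det(I-C(p)^{n-1}C(y))$ is affine and vanishes at $p$. By cyclic symmetry, its slope is $\kappa_n$. This gives \eqref{eq:weighted}.
\end{proof}

\subsection{Changing the roof function}

Let $g(x)=\cos2\pi(x_0+\omega)$, where $\omega\in\R$ will be chosen later. For small real $\delta$, let $\varphi^\delta$ be the suspension of $f$ with roof function $1+\delta g$. It is a transitive volume-preserving analytic Anosov flow on the mapping torus of $f$.

For $z_0\in\C^*$, let $\rho_{z_0}$ be the character that takes the value $z_0^n$ on loops of degree $n$ over the base circle. By the Wang sequence, it is acyclic if neither $z_0$ nor $z_0^{-1}$ is an eigenvalue of any $\Lambda^kC(p+1)$. Call these finitely many eigenvalues and their inverses \emph{exceptional}.

Set $S_ng=\sum_{j<n}g\circ f^j$ and
\[
D_k(\sigma,z)=\exp\Bigg(-\sum_{n\geq1}\frac{z^n}n\sum_{f^nx=x}\frac{e^{-\sigma S_ng(x)}\tr\Lambda^kDf^n(x)}{|\det(I-Df^n(x))|}\Bigg).
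\]
These determinants extend to entire functions of $z$ \cite{Fried95,BT}. They are then entire in $(\sigma,z)$ by Hartogs' lemma, in the form \cite[Lemma 5.3.1]{JZ}. Let $u$ be the unstable dimension of $f$. Since $\operatorname{sign}\det(I-Df^n)=(-1)^u\Delta$, we have
\[
\zeta_{\varphi^\delta,\rho_{z_0}}(s)=Z(\delta s,z_0e^{-s}),\qquad Z=\prod_{k=0}^dD_k^{(-1)^{k+u}} .
\]
By \eqref{eq:trace}, the non-exceptional zeros of $D_k(0,\cdot)$ are, with multiplicities, those of
\begin{equation}\label{eq:zeros}
\prod_{m\geq1}\det\big(I-za^m\Lambda^kC(p)\big)\det\big(I-z\bar a^m\Lambda^kC(p)\big).
\end{equation}
By \eqref{eq:weighted} and its complex conjugate,
\begin{equation}\label{eq:variation}
\partial_\sigma\log Z(0,z)=(-1)^u\,\frac{1-|a|^2}2\sum_{m,n\geq1}z^n\kappa_n\big(\mathrm e(-\omega)a^{mn-1}+\mathrm e(\omega)\bar a^{mn-1}\big),
\end{equation}
up to a rational function with only exceptional poles.

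\begin{proof}[Proof of Theorem~\ref{thm:counter}(ii)]
Take $d\geq3$, so that the flows have dimension $d+1\geq4$. The eigenvalues of $C(p)$ are the solutions of $\sum_{i\in J}\mu^i=p$. The solution $1$ is simple, because $\sum_{i\in J}i=d-1\neq0$. By the triangle inequality, it is the only solution on the unit circle. Let $\mu_1,\dots,\mu_{d-1}$ be the others. Differentiating the simple root with respect to $y$, we find
\[
\kappa_n=-\frac1{d-1}\prod_{i=1}^{d-1}(1-\mu_i^n).
\]
We have $|\mu_1\cdots\mu_{d-1}|=1$, so some number $k_0\geq1$ of the $\mu_i$ lie outside the unit circle. Their product $\lambda$ is real, and $|\lambda|>1$. The product of the $\mu_i$ over any other set of indices has strictly smaller modulus.

Choose $a$ with $|a|=|\lambda|^{-1}$ and $a^2\notin\R$, in such a way that $z_0=(a\lambda)^{-1}$ and $-z_0$ are not exceptional. Then $\rho_{z_0}$ is unitary and acyclic. By \eqref{eq:zeros}, the functions $D_{k_0}(0,\cdot)$ and $D_{k_0+1}(0,\cdot)$ have simple zeros at $z_0$, and the other $D_k(0,\cdot)$ do not vanish there. Hence, near $(0,z_0)$,
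\[
Z(\sigma,z)=U(\sigma,z)\,\frac{z-h_1(\sigma)}{z-h_2(\sigma)},
\]
where $U,h_1,h_2$ are holomorphic, $U$ does not vanish, and $h_1(0)=h_2(0)=z_0$. For small $\delta$, the zeta function is therefore holomorphic at $0$, with
\[
\zeta_{\varphi^\delta,\rho_{z_0}}(0)=U(0,z_0)\,\frac{z_0+\delta h_1'(0)}{z_0+\delta h_2'(0)} .
\]
At $\delta=0$, the derivative of the logarithm of its modulus is $\re\big((h_1'(0)-h_2'(0))/z_0\big)$.

Now $h_2'(0)-h_1'(0)$ is the residue of $\partial_\sigma\log Z(0,\cdot)$ at $z_0$. In \eqref{eq:variation}, the only geometric series with a pole at $z_0$ is the one with ratio $za\lambda$. So the residue is $\mathrm e(-\omega)$ times a non-zero constant independent of $\omega$. For a suitable $\omega$, the derivative above is non-zero, and $|\zeta_{\varphi^\delta,\rho_{z_0}}(0)|$ is not constant.

If $f$ reverses orientation, we pass to the mapping torus of $f^2$. This is an orientable double cover, and the lifted character is acyclic. The zeta function is multiplied by $Z(\delta s,-z_0e^{-s})$. By \eqref{eq:zeros}, no $D_k$ vanishes at $(0,-z_0)$. So the value of this factor at $s=0$ is finite, non-zero and independent of $\delta$.
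\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(iii)]
Take $d=2$, $a\notin\R$ and $z_0=a^{-1}$. Then $f$ preserves orientation. The exceptional numbers are real, so $\rho_{z_0}$ is acyclic. The matrix $C(2)$ has the double eigenvalue $1$. The identity $\det(I-C(2\cos t)^n)=2-2\cos nt$ gives $\kappa_n=-n$.

We have $Z=D_1/(D_0D_2)$. By \eqref{eq:zeros}, the functions $D_0(0,\cdot)$ and $D_2(0,\cdot)$ have simple zeros at $z_0$, and $D_1(0,\cdot)$ has a double zero. By \eqref{eq:variation}, $\partial_\sigma\log Z(0,\cdot)$ has a double pole at $z_0$. The factors $D_0$ and $D_2$ contribute at most simple poles, so $\partial_\sigma D_1(0,z_0)\neq0$.

For small $\delta\neq0$, the function $D_1(\delta s,z_0e^{-s})$ thus has a simple zero at $s=0$. So do $D_0(\delta s,z_0e^{-s})$ and $D_2(\delta s,z_0e^{-s})$. Hence $\zeta_{\varphi^\delta,\rho_{z_0}}$ has a simple pole at $0$.
\end{proof}

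\end{document}
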